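# A Weyl law in a sector for resonances and funnel forms of Fuchsian groups of infinite covolume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the resonances of every non-elementary geometrically finite hyperbolic surface of infinite area satisfy an exact quadratic Weyl law in a sector that contains a positive proportion of them. For every Hecke triangle group of infinite covolume we show further that, apart from a bounded set of spectral parameters, the resonant funnel forms with non-real parameter in this sector have multiplicity one and are cuspidal exactly when they are odd. The proofs use a three-term functional equation on the boundary of the convex core.

## 1. Introduction

### Motivational background

Let $\Gamma$ be a non-elementary geometrically finite Fuchsian group and $X=\Gamma\backslash\mathfrak H$. Elliptic elements are allowed. For cofinite $\Gamma$, three questions on Maass cusp forms have guided much of the theory: how many there are, whether their eigenvalues are simple, and whether they exist when no symmetry forces them to. Phillips and Sarnak [PS] predicted that the last answer is usually negative. For hyperbolic triangles with one cusp, Hillairet and Judge [HJ] proved this for generic angles.

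If $\Gamma$ has infinite covolume, eigenvalues are replaced by *resonances*, the poles of the continued resolvent $R(s)=(\Delta-s(1-s))^{-1}$. Bruggeman and Pohl [BP] studied the corresponding automorphic forms for the Hecke triangle groups $\Gamma_\lambda$, $\lambda>2$, which are generated by $z\mapsto z+\lambda$ and $z\mapsto-1/z$. A *resonant funnel form* with parameter $s$ is a $\Gamma$-invariant solution of $\Delta u=s(1-s)u$ such that $y^{-s}u$ extends real-analytically across the ordinary set and $u=by^{1-s}+O(e^{-cy})$ at each cusp. It is *cuspidal* if all coefficients $b$ vanish. We denote the two spaces by $\mathcal A^1_s\supseteq\mathcal A^0_s$. In [BP] they are identified, for $0<\operatorname{Re}s<1$ and $s\ne\frac12$, with eigenspaces of transfer operators. That identification leaves the three questions open.

The counting problem is unresolved in general. Guillopé and Zworski [GZ1, GZ2] showed that the number of resonances in a disc of radius $T$ has order $T^2$. Borthwick [Bo2] found a geometric constant for the upper bound. Near the critical line there are fractal upper bounds and spectral gaps; see [GLZ] and, for recent results, [CD, So]. Asymptotics are known for elementary surfaces, where variables separate. We know of no non-elementary surface of infinite area for which an asymptotic formula of order $T^2$ has been proved in any region.

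### Aim of this article

We provide such a formula for all these surfaces. We write resonances as $1-s$ and let $N(\varphi,T)$ count, with multiplicity, those with
$$\operatorname{Re}s>1,\qquad |s|\le T,\qquad 0<\arg s\le\varphi .$$
An *orthogeodesic* is a geodesic arc in the convex core that is perpendicular to the boundary at both ends. Let $d$ be the least length of an orthogeodesic, let $m$ be the number of oriented orthogeodesics of that length, and set
$$\varphi_0=\arctan(d/\pi).$$

**Theorem A.** *Let $\Gamma$ be non-elementary, geometrically finite and of infinite covolume. There are $\varphi_1\in(\varphi_0,\pi/2)$ and a continuous function $C_\Gamma$ on $[0,\varphi_1)$ such that*
$$N(\varphi,T)=C_\Gamma(\varphi)\,T^2+o(T^2)\qquad(T\to\infty).$$
*The function $C_\Gamma$ vanishes on $[0,\varphi_0]$. It is real-analytic and strictly increasing on $(\varphi_0,\varphi_1)$, and*
$$C_\Gamma(\varphi)\sim\frac{m(\pi^2+d^2)}{4\pi}\cdot\frac{\varphi-\varphi_0}{\log\frac1{\varphi-\varphi_0}}\qquad(\varphi\downarrow\varphi_0).$$

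The constant is given by a finite-dimensional concave maximization problem; see (6.2) and (6.6). For Hecke triangle groups we can answer the other two questions as well. Parity refers to $z\mapsto-\bar z$.

**Theorem B.** *Let $\Gamma=\Gamma_\lambda$ with $\lambda>2$. Then $m=1$ and $\sinh(d/2)=2/\sqrt{\lambda^2-4}$, and $\varphi_1$ can be chosen such that the following holds.*

*(i) For all sufficiently large non-real $s$ with $|\arg s|<\varphi_1$ we have $\dim\mathcal A^1_{1-s}\le1$. An element of $\mathcal A^1_{1-s}$ is cuspidal if and only if it is odd.*

*(ii) Let $\varphi<\varphi_1$. Among the $s$ with $|s|\le T$ and $0<\arg s\le\varphi$, there are $\frac12C_\Gamma(\varphi)T^2+o(T^2)$ for which $\mathcal A^0_{1-s}\neq0$. The same formula counts those for which $\mathcal A^1_{1-s}$ contains a non-cuspidal form.*

Neither theorem has a genericity hypothesis. They do fall short of a Weyl law for the whole disc. We give no explicit lower bound for $\varphi_1-\varphi_0$, and the sector does not reach the strip considered in [BP].

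The first step is a new functional equation. If $\Gamma$ has no cusps, it reads
$$f(t+i\pi)+f(t-i\pi)=-2\cos(\pi s)\,|\Phi'(t)|^{1-s}f(\Phi(t)), \tag{1.1}$$
where $\Phi$ is an expanding map of the boundary of the convex core. Its branches are defined on the intervals that occur in Basmajian's identity [Ba].

Frobenius' determinant formula [Fr] turns the Fredholm determinant of (1.1) into a sum of Coulomb gas integrals with complex weights. We evaluate them by a complex version of the change-of-variables method of [Sh, BFG]; for complex potentials see also [GKL]. Sums over particle numbers of this kind, and the logarithm in Theorem A, are familiar from matrix models [BDE, BGK, Ey]. The remaining danger is cancellation in the sum. We exclude it at values of $|s|$ supplied by simultaneous Diophantine approximation.

Section 2 collects preliminaries and Section 3 derives the functional equation. Sections 4 and 5 treat the integrals. Theorems A and B are proved in Sections 6 and 7.

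## 2. Preliminaries

We set $T=|s|$, $\sigma=\operatorname{Re}s$ and $\varphi=\arg s$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear.

### 2.1. The boundary map

For each funnel $c$ choose a component $I_c=g_c(0,\infty)$ of the ordinary set, with $g_c\in\mathrm{SL}_2(\mathbb R)$. Let $\ell_c$ be the translation length of a generator of its stabilizer. For $J=\gamma I_c$ put
$$v_J(t)=\gamma g_c\,(e^{t/2},e^{-t/2})^\top .$$
This is well defined up to sign and shifts of $t$ by $\ell_c\mathbb Z$. The parameter $t$ identifies the boundary of the convex core with $\partial=\bigsqcup_c\mathbb R/\ell_c\mathbb Z$.

Fix $I=I_c$ and conjugate so that $g_c=1$. A vector representing a point of $(-\infty,0)$ has the form $v=\pm r(-e^{a/2},e^{-a/2})^\top$ with $r=r(v)>0$. Here $a=a(v)$ is the foot of the perpendicular from that point to the imaginary axis. With $\wedge$ denoting the determinant,
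$$|v_I(t)\wedge v|=2r(v)\cosh\frac{t-a(v)}2 . \tag{2.1}$$

For $J\ne I$, the map $t\mapsto a(v_J(t))$ is a diffeomorphism of $\mathbb R$ onto an interval $(p-\beta,p+\beta)$, the *shadow* of $J$. The shadows project to disjoint intervals in $\partial$, one for each oriented orthogeodesic, and $p$ is the initial point of that orthogeodesic. Let $\Phi$ be the inverse map, from the union of the shadows to $\partial$. Since $|v_J\wedge v_J'|=1$, we have $r(v_J(t))^2=|\Phi'(a)|$ for $t=\Phi(a)$.

Let $d_J$ be the length of the orthogeodesic. Then $\sinh\beta\,\sinh d_J=1$, and $e^{\Phi(p)-\Phi(p+a)}=\sinh\frac{\beta+a}2\big/\sinh\frac{\beta-a}2$. Therefore
$$|\Phi'(p+a)|=\frac{\sinh\beta}{\cosh\beta-\cosh a}=\cosh d_J+\sinh d_J\cosh\big(\Phi(p+a)-\Phi(p)\big). \tag{2.2}$$
Disjointness of the shadows gives $\sum 1/\sinh d_J<\infty$. Hence
$$V=\log|\Phi'|-d\ge0$$
vanishes at exactly $m$ points $p_1,\dots,p_m$. These minima are non-degenerate, and $V$ has a positive lower bound outside any neighborhood of them. The map $\Phi$ permutes the $p_j$, by reversing orientation.

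### 2.2. Scattering theory

For each cusp $i$ let $g_i$ be a scaling matrix of width one. Put $v_i=g_i(1,0)^\top$ and $\mathcal V_i=\Gamma v_i/\pm1$. Let $P(z,v)=\operatorname{Im}z/|(z,1)^\top\wedge v|^2$. For $\sigma>1$, $f\in C^\infty(\partial)$ and $b=(b_i)$, the Poisson transform is
$$E_s(f,b)(z)=\sum_J\int_{\mathbb R}P(z,v_J(t))^sf(t)\,dt+\sum_ib_i\sum_{v\in\mathcal V_i}P(z,v)^s .$$
We use the following facts for $\sigma>1$, $s\notin\mathbb R$; see [GZ2] and [Bo1, Chapter 7]. Put $c(s)=\sqrt\pi\,\Gamma(s-\frac12)/\Gamma(s)$.

* Near $I=(0,\infty)$, with $\rho=y/x$, we have $E_s(f,b)=\rho^{1-s}F+\rho^sF'$. The functions $F,F'$ are smooth up to the boundary, and $F|_\partial=c(s)f$. At the cusp $i$, the constant term is $b_iy^s+c(s)b_i'y^{1-s}$ and the remainder decays exponentially. In particular, $E_s$ is injective.
* The scattering matrix $S_s(f,b)=(F'|_\partial,b')$ is symmetric. Its funnel component arises from $E_s$ by replacing $P(z,v)$ with $|v_I(t)\wedge v|^{-2}$, where the term $J=I$ is defined by analytic continuation. Its cusp component arises by replacing $P(z,v)$ with $|v_i\wedge v|^{-2}$, omitting $v=v_i$, and summing modulo the stabilizer of $v_i$.
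* There are diagonal matrices $N_s,N_s'$ of holomorphic, zero-free scalar factors such that
$$R(1-s)=R(s)+E_sN_sS_s^{-1}N_s'E_s^\top. \tag{2.3}$$

The references assume that $\Gamma$ is torsion-free. In general one applies them to a torsion-free normal subgroup of finite index and restricts to $\Gamma$-invariant functions.

The cusp block $S^{cc}(s)$ of $S_s$ is a symmetric matrix. Its entries are Dirichlet series with real coefficients and exponents tending to infinity, absolutely convergent for $\sigma>1$.

## 3. A three-term equation on the boundary

We define operators $G$ and $B_s$ on $L^2(\partial)$ by their multipliers on $e^{ikt}$:
$$G:\ \frac1{\cosh\pi k},\qquad B_s:\ \frac{\Gamma(s+ik)\Gamma(s-ik)}{\Gamma(2s)}.$$
They are the convolutions over $\mathbb R$ with $(2\pi\cosh\frac t2)^{-1}$ and $(2\cosh\frac t2)^{-2s}$. The kernel $G(y,x)$ is strictly positive definite. It is positive if $x$ and $y$ lie on the same circle, and zero otherwise. Further we set
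$$M_sf=|\Phi'|^{1-s}\,f\circ\Phi,\qquad A_s=\cos(\pi s)\,GM_s,\qquad\kappa=\cos(\pi s)\,e^{-sd},$$
with $M_sf=0$ off the shadows.

Substituting $t=\Phi(a)$ and using (2.2) gives $\|M_s\|\le Ce^{-\sigma d}$ for $\sigma\ge1$. So the singular values of $A_s$ satisfy
$$s_j(A_s)\le C|\kappa|e^{-cj}. \tag{3.1}$$

To the cusp $i$ we attach the finite measure $\omega_i=\sum r(v)^{-2s}\delta_{a(v)}$ on $\partial$. On the circle $c$, the sum runs over $v\in\mathcal V_i$ modulo the stabilizer of $I_c$. Let
$$\mathbb A_s(f,b)=\Big((1+A_s)f+\cos(\pi s)\sum_ib_iG\omega_i,\ \ \big(\langle f,B_s\omega_i\rangle\big)_i+S^{cc}(s)b\Big).$$
The determinants $D(s)=\det\mathbb A_s$ and $D_0(s)=\det(1+A_s)$ are holomorphic for $\sigma>1$. Without cusps they coincide, and $\mathbb A_sf=0$ is equation (1.1).

**Theorem C.** *Let $\sigma>1$ and $s\notin\mathbb R$. Then $E_s$ maps $\ker\mathbb A_s$ isomorphically onto $\mathcal A^1_{1-s}$. The multiplicity of the resonance $1-s$ equals the order of vanishing of $D$ at $s$.*

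*Proof.* The term $J=I$ of $S_s$ is convolution with $|2\sinh\frac t2|^{-2s}$. Its multiplier is a sum of two beta integrals:
$$\mathrm B(s+ik,1-2s)+\mathrm B(s-ik,1-2s)=\frac{\Gamma(s+ik)\Gamma(s-ik)}{\Gamma(2s)}\cdot\frac{\cosh\pi k}{\cos\pi s}.$$
Thus this term is $S^0_s=B_sG^{-1}/\cos\pi s$, which is invertible on $C^\infty(\partial)$.

By (2.1), and the substitution $t=\Phi(a)$ on each $J\ne I$, the other terms of the funnel component add up to $B_s(M_sf+\sum b_i\omega_i)$. By symmetry, $f$ contributes $\langle f,B_s\omega_i\rangle$ at the cusp $i$. Hence
$$S_s=\operatorname{diag}(S^0_s,1)\,\mathbb A_s. \tag{3.2}$$

Let $(f,b)\in\ker\mathbb A_s$. Then $f$ is the image of a finite measure under $G$, so its Fourier coefficients are $O(e^{-\pi|k|})$. By (3.2), each Fourier mode of $E_s(f,b)$ in a funnel is $c(s)\hat f(k)e^{ikt}\rho^{1-s}$ times a hypergeometric factor. That factor is $O(e^{C|k\rho|})$ for small complex $\rho$. So the Fourier series converges near $\rho=0$, and $E_s(f,b)\in\mathcal A^1_{1-s}$.

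Conversely, given $u\in\mathcal A^1_{1-s}$, choose $(f,b)$ such that $E_s(f,b)$ has the same leading coefficients as $u$. These determine all terms $\rho^{1-s+j}$, because $2s\notin\mathbb Z$. The difference is therefore an $L^2$-eigenfunction with non-real eigenvalue, so it vanishes. It follows that $S_s(f,b)=0$.

By [GS], the order of $D$ is the rank of the block Hankel matrix formed from the principal part of $\mathbb A_s^{-1}$. This rank is unchanged by holomorphic injective factors on the left and by transposes of such factors on the right. By (2.3) and (3.2), it equals the corresponding rank for $R$ at $1-s$. In the variable $s(1-s)$, the higher polar coefficients of $R$ arise from the residue by applying powers of $\Delta-s(1-s)$. So that rank is the rank of the residue, which is the multiplicity. ∎

## 4. Complex perturbations of the Gaussian ensemble

We consider finitely many species $j$ of particles. Suppose we are given functions $V_j(a)$, $w_j(a)$, $W_{jk}(a,b)=W_{kj}(b,a)$ and vector-valued functions $L_j(a)$. All are bounded and holomorphic for $a,b$ in a disc $\mathbb D$ around $0$. Assume that $V_j$ is real on the real axis, with $V_j(0)=V_j'(0)=0<V_j''(0)$.

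Let $\zeta_j^0$ be the increasing local solution of $V_j(\zeta_j^0(x))=x^2/2$. Put $U_j=\zeta_j^0([-R,R])$ for a small fixed $R$. For $n=(n_j)$ and a real vector $\mu$, define
$$I_{n,\mu}=\prod_j\frac1{n_j!}\int\prod_j\Delta_j^2\;\exp\Big(\sum_\alpha(-sV+\mu\cdot L+w)(a_\alpha)+\frac12\sum_{\alpha,\beta}W(a_\alpha,a_\beta)\Big)\,da .$$
Here $n_j$ variables range over $U_j$, and $\Delta_j$ is their Vandermonde product. Each function carries the species indices of its arguments, and the double sum includes $\alpha=\beta$. The Gaussian integral for one species is
$$Z_n(s)=(2\pi)^{n/2}s^{-n^2/2}\prod_{l<n}l!\,.$$
We write $|n|=\sum n_j$, and let $\delta$ stand for any quantity $O(\varepsilon\log\frac1\varepsilon)$. For $n\le\varepsilon T$ and large $T$,
$$e^{-\delta T}\le|Z_{n+1}/Z_n|\le C. \tag{4.1}$$

**Proposition 4.1.** *There are functions $F(t,u)$ and $F_1(t,u)$, holomorphic near $0$, with the following properties. Put*
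$$J_{n,\mu}=\prod_jZ_{n_j}(s)\cdot\exp\big(s^2F(n/s,\mu/s)+sF_1(n/s,\mu/s)\big).$$
*Let $\varphi$ stay in a compact subset of $(-\frac\pi2,\frac\pi2)$. Let $\varepsilon$ be small, $T\ge T_0(\varepsilon)$, and $|n|,|\mu|\le\varepsilon T$.*

*(i) We have $I_{n,\mu}=J_{n,\mu}(1+O(\sqrt\varepsilon))$.*

*(ii) If the integrand is multiplied by $\prod_\alpha\psi(a_\alpha)$, where the $\psi_j$ are holomorphic and bounded by $K$ on $\mathbb D$, then the integral is at most $2K^{|n|}|J_{n,\mu}|$ in modulus.*

*(iii) The function $F$ does not depend on $w$, and $F(0,u)=0$. Up to terms of order three,*
$$F=\tfrac12\sum_{j,k}t_jt_k\big(W_{jk}(0,0)-\delta_{jk}\log V_j''(0)\big)+\sum_jt_j\,u\cdot L_j(0).$$
*Further, $F_1=\sum_jt_j\Lambda_j(w_j)$ with linear functionals $\Lambda_j$ that depend holomorphically on $(t,u)$ and reduce to evaluation at $0$ for $t=u=0$. Setting $t_j=0$ deletes the species $j$.*

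*(iv) Suppose that $V,W,w$ are even and $L$ is odd. Then $F$ and $F_1$ are even in $u$. Their values at $u=0$ do not change if we add to $W$ a function that is odd in each variable.*

*Proof.* **Change of variables.** Let $\mathfrak s_t(f)=\frac1{2\pi}\int_{-2}^2f(\sqrt t\,y)\sqrt{4-y^2}\,dy$. This is holomorphic in $t$ near $0$. For $\zeta_j$ close to $\zeta^0_j$ in $H^\infty(|x|<8R)$, put
$$Q_{jk}(x,y)=W_{jk}(\zeta_j(x),\zeta_k(y))+2\delta_{jk}\log\frac{\zeta_j(x)-\zeta_j(y)}{x-y}.$$
For small $R$ this is bounded and holomorphic on $\{|x|<8R,\ |y|<4R\}$, and it depends holomorphically on $\zeta$. We solve
$$-V_j(\zeta_j(x))+\frac{x^2}2+u\cdot L_j(\zeta_j(x))+\sum_kt_k\,\mathfrak s_{t_k}\big(Q_{jk}(x,\cdot)\big)=c_j \tag{4.2}$$
for functions $\zeta_j$ and constants $c_j$. At $t=u=0$ the solution is $(\zeta^0,0)$. The linearization there is $(\dot\zeta,\dot c)\mapsto-x\dot\zeta/(\zeta^0)'-\dot c$, which is an isomorphism $H^\infty\times\mathbb C\to H^\infty$ for each species. The implicit function theorem gives a unique nearby solution, holomorphic in $(t,u)$. Define
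$$F=\sum_jt_jc_j-\frac12\sum_{j,k}t_jt_k\,(\mathfrak s_{t_j}\otimes\mathfrak s_{t_k})(Q_{jk}),\qquad F_1=\sum_jt_j\,\mathfrak s_{t_j}(w_j\circ\zeta_j).$$
Evaluating (4.2) at $x=0$ gives (iii). In the situation of (iv), $-\zeta(-x)$ solves (4.2) for $-u$. By uniqueness, $F$ and $F_1$ are even in $u$, and $\zeta$ is odd for $u=0$. Since $\mathfrak s_t$ annihilates odd functions, (iv) follows.

**The contour.** Take $t=n/s$ and $u=\mu/s$. We deform $U_j$ into the arc $\zeta_j(e^{-i\varphi/2}[-R,R])$ and two end pieces. The end pieces stay within $O(\varepsilon)$ of the $\zeta_j^0$-images of the circular arcs from $\pm R$ to $\pm Re^{-i\varphi/2}$. On them, $\operatorname{Re}(sV_j)\ge cT$.

On the main arc substitute $a=\zeta_j(x)$. The logarithm in $Q$ accounts for the change of the Vandermonde products, and its diagonal terms give the Jacobian. Let $\nu_j=\sum_\alpha\delta_{x_\alpha}-n_j\mathfrak s_{t_j}$, with the sum over species $j$. By (4.2), the integrand becomes exactly
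$$\prod_j\Delta_j(x)^2\,e^{-s\sum x_\alpha^2/2}\;e^{s^2F+sF_1}\,e^{\mathcal R},\qquad\mathcal R=\tfrac12(\nu\otimes\nu)(Q)+\nu(w\circ\zeta). \tag{4.3}$$

**Fluctuations.** The variables $y_\alpha=s^{1/2}x_\alpha$ are real. After division by $\prod Z_{n_j}(s)$, the Gaussian factor in (4.3) is the law of independent Gaussian unitary ensembles. We use two facts on these.

* Symmetric $1$-Lipschitz functions of $y$ satisfy the Gaussian concentration inequality.
* The expected distribution function of $y/\sqrt{n_j}$ is within $C/n_j$ of that of the semicircle law [GT]. The same bound holds for the $L^1$-distance, by concentration of the largest eigenvalue.

The first fact shows that all $|x_\alpha|\le R$ outside an event of probability $O(e^{-cT})$. Each $\nu_j$ has mass zero, so Taylor expansion gives
$$|\mathcal R|\le C(Y+Y^2),\qquad Y=\sum_j\sum_{l\ge1}(3R)^{-l}\,|\nu_j(x^l)|.$$
Extend $Y$ to all configurations by truncating each $x_\alpha$ at modulus $R$. The truncated power $x^l$ has Lipschitz constant $lR^{l-1}$. So $\nu_j(x^l)$ has Lipschitz constant at most $lR^{l-1}\sqrt\varepsilon$ in $y$. By the second fact its mean is $O(lR^{l-1}\sqrt\varepsilon)$.

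It follows that both the mean and the Lipschitz constant of $Y$ are $O(\sqrt\varepsilon)$. Concentration gives $\mathbb E\,(e^{C(Y+Y^2)}-1)=O(\sqrt\varepsilon)$. Thus the main arcs contribute $J_{n,\mu}(1+O(\sqrt\varepsilon))$, and the integral of the absolute value over them is $|J_{n,\mu}|(1+O(\sqrt\varepsilon))$.

**End pieces.** Suppose that $k\ge1$ particles lie on end pieces, and let $n'$ count the others. All factors involving the $k$ particles are together at most $e^{(C\varepsilon-c)kT}$.

For the other particles, (4.3) holds up to a factor $e^{O(k\varepsilon T)}$, since $c_j=O(\varepsilon)$. We may recenter $\nu_j$ at $n_j'\mathfrak s_{n_j'/s}$ at the same cost. Indeed, as functionals on $H^\infty(|x|<4R)$, the correction has norm $O(k)$ and $\nu_j$ has norm $O(\varepsilon T)$. The preceding estimate and (4.1) now bound the contribution by $e^{(\delta-c)kT}|J_{n,\mu}|$. Summing over $k$ proves (i). We have bounded the integral of the absolute value along the deformed contour, so (ii) follows as well. ∎

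## 5. The Fredholm expansion

Fredholm's formula gives
$$D_0(s)=\sum_{N\ge0}\frac{\kappa^N}{N!}\int\det\big[G(\Phi(x_\alpha),x_\beta)\big]_{\alpha,\beta\le N}\ \prod_\alpha|\Phi'(x_\alpha)|\,e^{-sV(x_\alpha)}\,dx . \tag{5.1}$$
We call $(x_\alpha,y_\alpha)$, with $y_\alpha=\Phi(x_\alpha)$, a *particle*. To handle cusps we also need
$$K(p',p)=\big\langle(1+A_s)^{-1}G\delta_p,\ B_s\delta_{p'}\big\rangle .$$
By (3.2), $\cos(\pi s)(1+A_s)^{-1}G$ is the inverse of the funnel block of $S_s$, composed with $B_s$. Hence $K(p',p)=K(p,p')$.

By the formula for Fredholm minors, $4^sD_0K(p',p)$ is given by (5.1) with one *additional particle* $(p,p'+a)$ in the determinant. Its variable $a\in\mathbb R$ is integrated against $e^{-sV_0(a)}$, where $V_0(a)=2\log\cosh\frac a2$. Likewise, $4^{ls}D_0\det[K(p_i',p_j)]_{i,j\le l}$ has $l$ additional particles.

### 5.1. Frobenius' formula

Let $q_c=e^{-2\pi^2/\ell_c}$, and let $\theta_k(t)$ be the Jacobi theta functions with nome $q_c$ and argument $\pi t/\ell_c$. The Fourier series of the Jacobi function $\operatorname{dn}$ shows that on the circle $c$,
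$$G(y,x)=g_c\,\frac{\theta_3(y-x)}{\theta_2(0)\,\theta_4(y-x)}$$
with a constant $g_c>0$. Frobenius' identity [Fr], shifted by a half period, states that
$$\det[G(y_\alpha,x_\beta)]_{\alpha,\beta\le N}=g_c^N\,\frac{\Theta_N\big(\sum(y_\alpha-x_\alpha)\big)}{\theta_2(0)}\,\frac{\prod_{\alpha<\beta}\theta_1(x_\alpha-x_\beta)\,\theta_1(y_\alpha-y_\beta)}{\prod_{\alpha,\beta}\theta_4(y_\alpha-x_\beta)}, \tag{5.2}$$
where
$$\Theta_N(t)=\sum_{\mu\in\mathbb Z+(N+1)/2}q_c^{\mu^2}e^{2\pi i\mu t/\ell_c}.$$
Thus $\Theta_N=\theta_2$ for even $N$ and $\Theta_N=\theta_3$ for odd $N$.

With several circles, the determinant vanishes unless each circle carries equally many $x$'s and $y$'s. In that case it is, up to sign, a product of factors (5.2).

### 5.2. The dominant terms

A particle has *species $j$* if $x=p_j+a$ with $a\in U_j$, where $V_j(a)=V(p_j+a)$. All other particles are called *far*. We regard species $j$ as a directed edge from the circle of $p_j$ to the circle of $\Phi(p_j)$. A vector $n\in\mathbb R^m$ is *neutral* if it is a circulation on this graph. Reversal of orientation shows that $(1,\dots,1)$ is neutral.

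We insert (5.2) into (5.1) and expand each $\Theta$. The terms without far particles are then integrals $I_{n,\mu}$, where $\mu=(\mu_c)$. Indeed, the $p_j$ are distinct, as are the $\Phi(p_j)$, and $\theta_4$ has no real zeros. So the Vandermonde squares are the only vanishing factors. The other factors have holomorphic logarithms, which define $W$ and $w$. The vector $L_j$ is purely imaginary on the real axis. We set
$$\tau_{n,\mu}=\kappa^{|n|}\,J_{n,\mu}\prod_c\frac{q_c^{\mu_c^2}}{\theta_2(0)} .$$

For each cusp $i$, let $r_i$ be the least value of $r(v)$ in $\omega_i$, and let $\mathcal P_i$ be the finite set of the corresponding atoms. The sets $\mathcal P_i$ are pairwise disjoint and avoid the shadows. Let $\mathcal P$ be their union.

We choose $\varepsilon$ small, then $\varepsilon_1\ll\varepsilon$, and then $\eta\ll\varepsilon_1$. Until Section 6.3 we assume that $|\varphi-\varphi_0|\le2\eta$ and that $T$ is large. Eventually $\varphi_1=\varphi_0+\eta$. We have
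$$\kappa=\tfrac12e^{-s(d+i\pi)}\big(1+O(e^{-cT})\big),\qquad|\kappa|\asymp e^{\gamma T},\qquad\gamma=\sqrt{\pi^2+d^2}\,\sin(\varphi-\varphi_0).$$
Sums over $(n,\mu)$ are restricted to $|n|\le\varepsilon_1T$ and $|\mu|\le\varepsilon T$. Let $\mathcal M$ be the maximum of $|\tau_{n,\mu}|$ over neutral integral $n$ and over $\mu$ with entries in $\frac12\mathbb Z$ in this range.

**Proposition 5.1.** *(i) We have*
$$D_0=\sum\pm\tau_{n,\mu}\big(1+O(\sqrt\varepsilon)\big)+O(e^{-cT}\mathcal M).$$
*The sum runs over neutral $n$ and the $\mu$ prescribed by (5.2). The sign depends only on $n$.*

*(ii) For fixed $l$, uniformly in the points, $|D_0\det[K(p_i',p_j)]_{i,j\le l}|\le4^{-l\sigma}e^{\delta T}\mathcal M$.*

*(iii) Let $p,p'\in\mathcal P$ lie on the circles $c,c'$. Then $4^sD_0K(p',p)$ has an expansion as in (i). Now $n$ is neutral after including an edge from $c$ to $c'$, and each term has the extra factor*
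$$(4\pi/s)^{1/2}\,\chi\,\exp\big(T(\alpha_p+\beta_{p'})(n/T,\mu/T)\big).$$
*Here $\chi$ is a constant, and $\alpha_p(x,y),\beta_{p'}(x,y)$ are $O(\varepsilon)$ with bounded gradients. If $c=c'$, the signs are those of (i), $\chi=g_c/\theta_4(p'-p)$, and*
$$\partial_y(\alpha_p+\beta_{p'})=2\pi i(p'-p)\ell_c^{-1}\mathbf e_c+O(\varepsilon).$$

*Proof.* The Fourier expansion of $G$, the Cauchy–Binet formula and Hadamard's inequality bound any $N\times N$ determinant of values of $G$ by $Ce^{-cN^2}$. Since $\eta\ll\varepsilon_1$, the terms with $N>\varepsilon_1T$ contribute $O(e^{-c'T^2})$ for some $c'>0$. For $N\le\varepsilon_1T$, the terms with $|\mu|>\varepsilon T$ are bounded on the real contour by $|\kappa|^NC^{N^2}e^{-c|\mu|^2}$. They are negligible in the same sense.

By (4.1), changing one $n_j$ by $1$ changes $|\tau_{n,\mu}|$ by a factor of at most $e^{\delta T}$. Consider a non-zero term with $k$ far and $l$ additional particles. By removing at most $k+l$ paths from the flow $n$ we obtain a neutral vector. So $|\tau_{n,\mu}|\le e^{(k+l)\delta T}\mathcal M$.

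Fix the positions of these $k+l$ particles. They act on the others through a function $\psi$ as in Proposition 4.1(ii), with $K=C^{k+l}$. Their mutual interaction is at most $C^{(k+l)^2}$, and they enter the terms of $\Theta$ through factors of modulus one. Integrating a far particle gives $O(|\kappa|e^{-cT})$. These terms therefore total at most $e^{(k+l)\delta T-ckT}\mathcal M$. Together with Proposition 4.1(i), this proves (i) and (ii).

For (iii), the range $a\notin U_0$ is negligible in the same way. We treat $a\in U_0$ as a species $0$ with $n_0=1$ and $W_{00}=0$. The interactions with the fixed point $p$ go into $w$, adding a function $w_j^p$ to $w_j$. Now expand $s^2F+sF_1$ in $t_0=1/s$. By Proposition 4.1(iii) and $V_0''(0)=\frac12$, we obtain the stated factor up to $1+O(\varepsilon)$, with
$$\alpha_p=\sum_{j\ge1}x_j\Lambda_j(w^p_j)-2\pi i\,y_c\,p/\ell_c,\qquad\beta_{p'}=e^{i\varphi}\,\partial_{t_0}F .$$
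Both are evaluated at $t_0=0$ and $(t,u)=e^{-i\varphi}(x,y)$. ∎

## 6. Proof of Theorem A

### 6.1. A maximization problem

Put $\xi=e^{i\varphi}$. Stirling's formula for the Barnes function gives
$$\tau_{n,\mu}=b_n\exp\big((T^2\Psi+T\Psi_1)(n/T,\mu/T)\big)\,(1+o(1)),\qquad b_n\asymp\prod_j(1+n_j)^{-1/12},$$
where $\Psi_1=|x|\log\pi+\xi F_1(x/\xi,y/\xi)$ and
$$\Psi(x,y)=-\xi(d+i\pi)|x|+\sum_j\frac{x_j^2}2\Big(\log\frac{x_j}\xi-\frac32\Big)-\sum_c\frac{2\pi^2}{\ell_c}y_c^2+\xi^2F\Big(\frac x\xi,\frac y\xi\Big).$$
Since $F$ and $F_1$ vanish for $t=0$, their pure $u$-derivatives are $O(\varepsilon)$. Their other derivatives are bounded. Hence, on $\{x\ge0,\ |x|\le\varepsilon_1,\ |y|\le\varepsilon\}$,
$$\operatorname{Hess}\operatorname{Re}\Psi\le-\tfrac12\log\tfrac1\varepsilon\,\|dx\|^2-c\,\|dy\|^2 . \tag{6.1}$$
We define
$$H(\varphi)=\max\{\operatorname{Re}\Psi(x,y):x\text{ neutral}\} \tag{6.2}$$
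on this set, and denote the unique maximizer by $(x_*,y_*)$.

For $\gamma\le0$, concavity gives $H=0$. For $\gamma>0$, put $L=\log(1/\gamma)$, $x=\gamma X/L$ and $y=\gamma Y/\sqrt L$. As $\gamma\downarrow0$, locally uniformly,
$$\frac L{\gamma^2}\operatorname{Re}\Psi\longrightarrow\sum_j\Big(X_j-\frac{X_j^2}2\Big)-\sum_c\frac{2\pi^2}{\ell_c}Y_c^2 .$$
The limit is maximal at $Y=0$ and the neutral vector $X=(1,\dots,1)$. By concavity the maximizers converge, so $x_{*j}\sim\gamma/L$ for every $j$.

For small $\eta$ and $\gamma>0$, the maximizer is thus a non-degenerate interior critical point on the neutral subspace. Therefore $H$ is real-analytic to the right of $\varphi_0$. Differentiating at the critical point gives
$$H'(\varphi)\sim\gamma'(\varphi)\,|x_*|\sim m(\pi^2+d^2)\,\frac{\varphi-\varphi_0}{\log\frac1{\varphi-\varphi_0}}\qquad(\varphi\downarrow\varphi_0). \tag{6.3}$$
We extend $H$ by zero to $[0,\varphi_0]$. It is then a $C^1$-function.

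### 6.2. Absence of cancellation

Fix $\varphi\in(\varphi_0,\varphi_1)$. Given finitely many real numbers and $\varepsilon'>0$, call $T$ *good* if $T$ times each of them is within $\varepsilon'$ of an integer. By recurrence for linear flows on tori, the good $T$ have bounded gaps. We take $\varepsilon'$ as small as needed in terms of $\varphi$ and $\varepsilon$. We will add finitely many numbers to the list in Section 6.3.

For now we require that, up to $O(\varepsilon')$,

* $Tx_*$ is a vector $n^*$ of even integers,
* $Ty_*$ is a vector $\mu^*$ of integers,
* $T\operatorname{Im}\partial_y\Psi(x_*,y_*)$ has entries in $4\pi\mathbb Z$.

Then $n^*$ is neutral. Put $\tau^*=\tau_{n^*,\mu^*}$ and $\Lambda=\operatorname{Re}\partial_x\Psi(x_*,y_*)$. The vector $\Lambda$ annihilates neutral vectors. From (6.1),
$$|\tau_{n^*+k,\,\mu^*+j}|\le C|\tau^*|\exp\big(T\Lambda\cdot k-c\log\tfrac1\varepsilon\,\|k\|^2-c\|j\|^2\big). \tag{6.4}$$
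So $\mathcal M\asymp|\tau^*|$, and the terms of $D_0$ with $n\ne n^*$ contribute $O(\varepsilon^c|\tau^*|)$. For $n=n^*$, Taylor's formula and the third requirement give
$$\tau_{n^*,\,\mu^*+j}=\tau^*\prod_cq_c^{j_c^2}\cdot\exp O\big(\varepsilon(1+\|j\|^2)\big).$$
All particle numbers are even, so each $j_c$ runs over $\mathbb Z+\frac12$. The leading terms of this sum are positive multiples of $\tau^*$. We obtain, for good $T$,
$$D_0=\pm\tau^*\prod_c\theta_2(0)\cdot\big(1+O(\varepsilon^c)\big),\qquad\log|D_0|=T^2H(\varphi)+O(T).$$

### 6.3. The contribution of the cusps

We claim that for good $T$ and $p,p'\in\mathcal P$,
$$K(p',p)=4^{-s}(4\pi/s)^{1/2}\,e_pe_{p'}\big(G(p',p)+O(\varepsilon^c)\big),\qquad e_p=e^{T\operatorname{Re}(\alpha_p+\beta_p)/2}. \tag{6.5}$$
Here $\alpha_p$ and $\beta_p$ are evaluated at $(x_*,y_*)$. We add the requirement that $T\operatorname{Im}\alpha_p$ and $T\operatorname{Im}\beta_p$ be close to $2\pi\mathbb Z$.

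If $p$ and $p'$ lie on the same circle $c$, we repeat Section 6.2 with Proposition 5.1(iii). Now $j_c$ runs over $\mathbb Z$, and its sum produces $\theta_3(p'-p)$ in place of $\theta_2(0)$. This gives (6.5) with $e^{T\operatorname{Re}(\alpha_p+\beta_{p'})}$ in place of $e_pe_{p'}$. We multiply this formula by the one for $K(p,p')$, which is the same number, and take square roots.

If the circles differ, then $n\ne n^*$ in every term. By (6.4) we gain a factor $O(\varepsilon^c)e^{T\Lambda\cdot k}$. The number $\Lambda\cdot k$ depends only on the two circles and changes sign when they are exchanged. So it cancels in $K(p',p)K(p,p')$. This proves (6.5).

We also allow $0<\varphi<\varphi_0$. There $A_s$ is exponentially small by (3.1), so $D_0\to1$. Laplace's method gives (6.5) with $e_p=1$ and error $o(1)$, and $K=O(4^{-\sigma})$ uniformly.

The atoms of $\omega_i$ outside $\mathcal P_i$ have total mass $O(r_i^{-2\sigma}e^{-cT})$. By Proposition 5.1(ii), or by the last bound, they are negligible. Taking the Schur complement in $\mathbb A_s$, we find
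$$D=D_0\det\big(S^{cc}(s)-z\,N(\mathcal G+\mathcal E)N\big),\qquad z=\cos(\pi s)\,4^{-s}(4\pi/s)^{1/2}.$$
Here $N$ is diagonal with entries $r_i^{-2s}(\sum_{p\in\mathcal P_i}e_p^2)^{1/2}$. The real symmetric matrix $\mathcal G$ is a compression of $[G(p',p)]_{p,p'\in\mathcal P}$, so $c\le\mathcal G\le C$. The error $\mathcal E$ is $O(\varepsilon^c)$, or $o(1)$ if $\varphi<\varphi_0$.

Every minor of $S^{cc}(s)$ is either zero or asymptotic to $be^{-\beta s}$ with $b,\beta$ real. We add the requirement that these $e^{-\beta s}$, as well as $r_i^{-2s}$, $4^{-s}$ and $e^{-i\pi s}$, have argument $O(\varepsilon')$. This has two consequences:

* $\arg z=-\varphi/2+O(\varepsilon')$;
* each minor of $N^{-1}S^{cc}(s)N^{-1}/|z|$ is $1+O(\varepsilon')$ times the corresponding minor of the real symmetric matrix $\mathcal X=|N|^{-1}S^{cc}(\sigma)|N|^{-1}/|z|$.

The matrix $\mathcal Y=\mathcal X-\frac z{|z|}(\mathcal G+\mathcal E)$ has a uniformly definite imaginary part. So $\mathcal Y^{-1}$ is bounded, and hence so is $(\mathcal X+i)\mathcal Y^{-1}$. This gives $|\det\mathcal Y|\ge c\,|\det(\mathcal X+i)|$.

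Every minor of $\mathcal X$ is at most $|\det(\mathcal X+i)|$ in modulus. By Laplace expansion, replacing $\mathcal X$ with $N^{-1}S^{cc}(s)N^{-1}/|z|$ changes $\det\mathcal Y$ by $O(\varepsilon')|\det(\mathcal X+i)|$. Hence $|D/D_0|\ge e^{-CT}$. We have shown:

**Proposition 6.1.** *For each $\varphi\in(0,\varphi_1)\smallsetminus\{\varphi_0\}$ we have $\log|D(Te^{i\varphi})|\ge T^2H(\varphi)-O(T)$ for all large $T$ in a set with bounded gaps.*

### 6.4. Counting zeros

By Proposition 5.1(ii) near $\varphi_0$, and by (3.1) for smaller angles,
$$\log|D(Te^{i\varphi})|\le T^2H(|\varphi|)+O(T)$$
uniformly for $|\varphi|\le\varphi_1$. For negative angles we use $D(\bar s)=\overline{D(s)}$. Put
$$u_T(\zeta)=T^{-2}\log|D(T\zeta)|,\qquad h(\zeta)=|\zeta|^2H(|\arg\zeta|).$$
The $u_T$ are subharmonic, and $u_T\le h+o(1)$ locally uniformly. By Proposition 6.1, for a dense set of $\zeta$ there are points $\zeta_T\to\zeta$ with $u_T(\zeta_T)\to h(\zeta)$.

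By [Hö, Theorem 4.1.9], the family is precompact in $L^1_{\rm loc}$. Each subharmonic limit $u$ satisfies $u\le h$, with equality on that dense set. Upper semicontinuity forces $u=h$.

The rescaled zero measures of $D$ therefore converge to the Riesz measure of $h$. In polar coordinates $(\rho,\varphi)$ this is $\frac1{2\pi}(H''+4H)\,\rho\,d\rho\,d\varphi$. It charges no ray and no circle. Summing over dyadic annuli and applying Theorem C, we obtain the Weyl law with
$$C_\Gamma(\varphi)=\frac1{4\pi}\Big(H'(\varphi)+4\int_0^\varphi H\Big). \tag{6.6}$$
Its behavior at $\varphi_0$ follows from (6.3). On $(\varphi_0,\varphi_1)$ it is non-decreasing, real-analytic and non-constant, hence strictly increasing. This proves Theorem A. ∎

## 7. Parity, and the proof of Theorem B

Let $\Gamma=\Gamma_\lambda$.

### 7.1. Geometry

One boundary geodesic $\mathfrak g$ is the semicircle with center $\lambda/2$ and radius $h_0=\frac12\sqrt{\lambda^2-4}$. Modulo the reflection $z\mapsto-\bar z$, the convex core is the quadrilateral bounded by the imaginary axis, the unit circle, $\mathfrak g$ and the line $x=\lambda/2$.

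The reflections in the second and fourth sides preserve $\mathfrak g$. So every orthogeodesic, folded into the quadrilateral, must meet the imaginary axis. The unique shortest one therefore follows the common perpendicular, which is the unit circle. This gives $m=1$ and $\sinh(d/2)=1/h_0$. In particular, $h_0^2e^d>4$.

We place its foot at $0\in\partial=\mathbb R/\ell\mathbb Z$. The reflection then acts by $\mathcal Jf(t)=f(-t)$. The map $\Phi$ is odd, $\omega$ is even, and $\mathcal J$ commutes with $A_s$.

With the cusp at $\infty$, the numbers $r^{-2}$ are the Euclidean diameters of the boundary geodesics, divided by $\lambda$. The top of $\mathfrak g$ lies strictly above the isometric circles $|z-k\lambda|=1$ that bound the Ford domain. Hence the translates of $\mathfrak g$ are higher than all other boundary geodesics. Thus $\mathcal P=\{\ell/2\}$ and $r_1^{-2}=2h_0/\lambda$. The Ford domain also shows that $S^{cc}(s)=O(\lambda^{-2\sigma})$.

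For $0<\varphi\le\varphi_0-\eta$ and large $T$, the operator $1+A_s$ is invertible. So $\ker\mathbb A_s$ has dimension at most one, and its non-zero elements are even and non-cuspidal. From now on, $|\varphi-\varphi_0|\le\eta$.

### 7.2. Three series

There is one species and one circle. We sum over $\mu$ in Proposition 5.1. By Proposition 4.1(iv), $J_{n,\mu}=J_{n,0}\exp O(\varepsilon\mu^2)$. This gives
$$\det(1+zA_s)\approx\sum_nz^nP_n,\qquad P_n=\kappa^n\,\frac{\Theta_n(0)}{\theta_2(0)}\,J_{n,0}\,\big(1+O(\sqrt\varepsilon)\big).$$
Here $\approx$ allows an error of $O(e^{-cT})$ times the largest term, and the $P_n$ are locally holomorphic in $s$. We may take any $z$ with $\log|z\kappa|=O(\eta T)$.

Replacing $A_s$ by $\mathcal JA_s$ replaces $\Phi$ by $-\Phi$. In (5.2) this produces the sign $(-1)^{n(n-1)/2}$, adds to $W$ a function that is odd in each variable, and keeps $L$ odd. By Proposition 4.1(iv),
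$$\det(1+z\mathcal JA_s)\approx\sum_nz^nP_n^-,\qquad P_n^-=(-1)^{n(n-1)/2}P_n\big(1+O(\sqrt\varepsilon)\big).$$

Finally, $|\cos(\pi s)\,r_1^{-4s}4^{-s}|\ge|\kappa|\,4^\sigma\lambda^{-2\sigma}$. So the term $S^{cc}D_0$ in $D$ is negligible, and Proposition 5.1(ii) and (iii) give
$$-\frac{D(s)}{\cos(\pi s)\,r_1^{-4s}4^{-s}}\approx\sum_nP_n^* .$$
The term $P_n^*$ contains the additional particle $(\ell/2,\ell/2+a)$. Its theta factor is $\Theta_{n+1}(0)$. Its interaction with a particle of species $1$, at the origin of both variables, is
$$\theta_1(\ell/2)^2/\theta_4(\ell/2)^2=\theta_2(0)^2/\theta_3(0)^2=:k .$$
This is the elliptic modulus, so $0<k<1$.

Let $\varrho_n=P_{n+1}/P_n$, and define $\varrho_n^-$ and $\varrho_n^*$ in the same way. Proposition 4.1(iii) gives $\varrho_n^*/\varrho_n=k\,\Theta_{n+2}(0)\Theta_n(0)\Theta_{n+1}(0)^{-2}(1+O(\sqrt\varepsilon))$. Hence, up to factors $1+O(\sqrt\varepsilon)$,
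$$\varrho_n^-=(-1)^n\varrho_n,\qquad\varrho_n^*=\begin{cases}k^2\varrho_n&\text{if $n$ is even,}\\ \varrho_n&\text{if $n$ is odd.}\end{cases} \tag{7.1}$$
We have $Z_{n+1}/Z_n=\sqrt{2\pi}\,n!\,s^{-n-1/2}$. With Cauchy's estimate for the error factors, this shows that each of the three sequences satisfies
$$|\varrho_{n+1}/\varrho_n|\le C\varepsilon,\qquad\frac{d}{ds}\log\varrho_n=-(d+i\pi)+O(\sqrt\varepsilon). \tag{7.2}$$

The first inequality shows that, wherever $|z\varrho_n|\asymp1$, the series equals
$$z^nP_n\big(1+z\varrho_n+O(\varepsilon)\big). \tag{7.3}$$
It also shows that at a zero some neighbor of the largest term has comparable size. So every zero satisfies $z\varrho_n=-1+O(\varepsilon)$ for some $n$. If two of the series vanish at the same $s$, for values of $z$ of equal modulus, then (7.1) and (7.2) force the two indices to agree.

### 7.3. Proof of Theorem B

By (7.2), (7.3) and Cauchy's estimate, all zeros of $D$ in the region are simple. Theorem C gives $\dim\mathcal A^1_{1-s}\le1$. So each form is even or odd. An odd form has vanishing constant term and is therefore cuspidal.

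Suppose that there is a non-zero even cuspidal form. It corresponds to an even $f\ne0$ with $(1+A_s)f=0$. Then $\det(1+A_s)$, $\det(1+\mathcal JA_s)$ and $D(s)$ all vanish. So for one index $n$, each of $\varrho_n,\varrho_n^-,\varrho_n^*$ equals $-1+O(\varepsilon)$. By (7.1), $n$ is even and $k^2=1+O(\sqrt\varepsilon)$. Since $k<1$ depends only on $\lambda$, this is false for small $\varepsilon$. This proves (i).

For (ii), factor $D_0=D^+D^-$ according to parity. The cuspidal forms correspond to the zeros of $D^-$. These are simple, because $D^-$ is a factor of $D$.

Let $\nu$ be an eigenvalue of $A_s$ with $|\nu|\ge1/T$, and take $z=-1/\nu$. Then $\nu=\varrho_n(1+O(\varepsilon))$ for some $n$. By (7.3) and Rouché's theorem, each $n$ occurs at most once, counting multiplicity. If $\nu$ has parity $\pm$, then $\pm\nu$ is an eigenvalue of $\mathcal JA_s$. So its parity is $(-1)^n$ by (7.1).

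By (3.1) and Weyl's inequality, the remaining eigenvalues have bounded absolute sum. Since $|\varrho_n|$ decreases, we get
$$\log|D^\pm|\le\tfrac12\sum_n\log^+|\varrho_n|+O(T)\le\tfrac12T^2H(\varphi)+O(T).$$
The argument of Section 6.4 applies to $D_0$ and shows that $T^{-2}\log|D^+D^-|(T\zeta)\to h(\zeta)$. Each of the two summands is at most $h/2+o(1)$, so each converges to $h/2$. Thus $D^-$ has $\frac12C_\Gamma(\varphi)T^2+o(T^2)$ zeros in the sector. The other zeros of $D$ belong to non-cuspidal forms, and Theorem A gives their number. ∎

## 8. Outlook

Theorem C holds for all non-real $s$ with $\operatorname{Re}s>1$. The restriction to $\varphi<\varphi_1$ comes from Proposition 4.1, which needs the number of particles to be a small multiple of $|s|$. As $\varphi$ grows, longer orthogeodesics should begin to contribute. We expect Theorem A to extend to all $\varphi<\pi/2$, with a piecewise analytic $C_\Gamma$ whose behavior at $\pi/2$ reflects the dimension of the limit set. We have not proved this.
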